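\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\G}{\Gamma}
\newcommand{\gd}{\delta}
\newcommand{\vep}{\varepsilon}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[A Bombieri--Vinogradov Theorem for Thin Orbits]{A Bombieri--Vinogradov Theorem for Thin Orbits with Applications to Sieves}
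\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be any non-elementary finitely generated subgroup of $\SL_2(\Z)$, with limit set of dimension $\gd>0$. The orbit $(0,1)\G$ has about $T^\gd$ points $(c,d)$ with $c^2+d^2<T$. We prove that the values of $c^2+d^2$ at these points have level of distribution $T^{\gd/2-\vep}$, whatever the spectral gap of $\G$ may be. Consequently $\gg T^\gd/\log T$ of the values have at most $R$ prime factors, for any $R>2/\gd+1/8$. One can take $R=5$ for every group with a cusp, $R=4$ if $\gd>0.514$, and $R=3$ if $\gd>0.684$. Kontorovich's original theorem gave $R=25$ for $\gd>149/150$, and later work gave $R=4$ for $\gd>0.984$. The method applies to every irreducible binary form of degree at least two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A sieve finds almost-primes in a sparse set of integers once the distribution of the set to large moduli is understood. The affine linear sieve of Bourgain, Gamburd and Sarnak \cite{BGS10} does this for the values of a polynomial on a group orbit. The number of prime factors it produces depends on a spectral gap, which for most groups is not explicit. Our goal is to replace this number, for binary forms on orbits in $\Z^2$, by a small one that depends only on the growth of the orbit.

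Let $\G\subset\SL_2(\Z)$ be non-elementary and finitely generated, and let $\gd\in(0,1]$ be the Hausdorff dimension of its limit set. Put
\[
\Or:=(0,1)\G,\qquad \Or(T):=\{(c,d)\in\Or: c^2+d^2<T\}.
\]
Given a binary form $f$, let $\Or(T,R)$ consist of those $x\in\Or(T)$ for which $f(x)$ has at most $R$ prime factors, counted with multiplicity. We start from the following result.

\begin{theorem}[Kontorovich \cite{K09}]\label{thm:K}
Let $f=c^2+d^2$. Suppose that $\G$ has a cusp at infinity, so that $\gd>1/2$, and let $\theta\in[1/2,\gd)$ be a spectral gap for the congruence subgroups of $\G$. Then $|\Or(T,R)|\gg T^\gd/\log T$ for $R>4/(\gd-\theta)$.
\end{theorem}

Gamburd's gap $\theta=5/6$ \cite{Gam} gives $R=25$ for $\gd>149/150$, and no gap can give less than $R=9$. There have been three main advances since.
\begin{enumerate}
\item Kontorovich and Oh \cite{KO} dispensed with the cusp, keeping $\gd>1/2$, and reached $R=13$ for $\gd$ near $1$.
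\item Hong and Kontorovich \cite{HK} doubled the exponent of distribution to $\gd-\theta$, which gives $R=7$ for $\gd$ near $1$.
\item Bourgain and Kontorovich \cite{BK} used bilinear forms to obtain the exponent $7/24-\vep$ for $\gd$ near $1$, and $R=4$ for $\gd>1-10^{-17}$. Ehrman \cite{E} extended $R=4$ to $\gd>0.984$.
\end{enumerate}
The first two depend on the size of the gap. The third embeds the orbit in all of $\Z^2$, at a cost that is affordable only for $\gd$ close to $1$. The argument below stays inside the orbit, and it needs expansion only in qualitative form.

Let $f$ be an integral binary form of degree $n\ge2$, irreducible over $\mathbb Q$. Let $\rho(q)$ be the number of its roots in $\PP(\Z/q\Z)$, and put
\[
\omega(q):=\rho(q)/|\PP(\Z/q\Z)|.
\]
Call $(\Or,f)$ \emph{primitive} if, for every $N\geq1$, some value of $f$ on $\Or$ is coprime to $N$. This always holds for $c^2+d^2$, since $f(0,1)=1$. Write $\nu(q)$ for the number of distinct primes dividing $q$, and set
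\[
\kappa_3=0.075,\qquad \kappa_4=0.104,\qquad \kappa_R=0.125\quad(R\ge5).
\]

\begin{theorem}[Main Theorem]\label{thm:main}
Let $\G\subset\SL_2(\Z)$ be any non-elementary finitely generated group, and let $f$ be as above. There is an integer $\B=\B(\G,f)$ such that the following hold as $T\to\infty$.
\begin{enumerate}
\item Fix $x_0\in\Or$, $\vep>0$ and $A\ge1$, and define
\begin{align*}
\Or^*(T)&:=\{x\in\Or(T):x\equiv x_0\ (\operatorname{mod}\B)\},\\
r(q)&:=\#\{x\in\Or^*(T):q\mid f(x)\}-\omega(q)|\Or^*(T)|.
\end{align*}
Then $|\Or^*(T)|\asymp T^\gd$, and there is $\eta>0$ such that
\begin{equation}\label{eq:BV}
\sum_{q\in\cQ}A^{\nu(q)}|r(q)|\ll T^\gd e^{-\eta\sqrt{\log T}}
\end{equation}
uniformly over all sets $\cQ$ of at most $T^{\gd/2-\vep}$ cube-free integers $q\le T$ coprime to $\B$.
\item If $(\Or,f)$ is primitive and $R\ge3$ satisfies $R>n/\gd+\kappa_R$, then
\[
|\Or(T,R)|\gg T^\gd/\log T.
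\]
\end{enumerate}
\end{theorem}

By part (1), the level of distribution is essentially the square root of the number of points, as in the Bombieri--Vinogradov theorem. For every $\gd<1$ this exceeds the level $T^{\gd-1/2}$ that \cite{HK} would give with $\theta=1/2$. Part (2) specializes as follows.

\begin{corollary}\label{cor:R}
For $f=c^2+d^2$ we have $|\Or(T,R)|\gg T^\gd/\log T$ with
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $R=3$ if $\gd>0.684$,
\item $R=4$ if $\gd>0.514$,
\item $R=5$ if $\gd>0.411$, hence for every group in Theorem \ref{thm:K}, and
\item any $R>2/\gd+1/8$ in general.
\end{enumerate}
\end{corollary}

\begin{remark}
One expects $R=1$ and the level $T^{\gd-\vep}$, and we prove neither. Our argument cuts a point into two pieces, and each piece must range over at least as many values as there are moduli. This stops it at $T^{\gd/2}$. The saving in \eqref{eq:BV} is also less than a power of $T$, though it is ample for the sieve.
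\end{remark}

\begin{remark}
If $\G$ has a cusp, then Iwaniec's theorem \cite{I78}, applied along a unipotent line, gives infinitely many values of $c^2+d^2$ with at most two prime factors; see \cite{K09}. Such a line contains only $O(T^{1/2})$ points of $\Or(T)$, so this does not give the counts above.
\end{remark}

\begin{remark}
The idea of the proof is to write $x=vwh$, where the vector $v$ and the matrix $h$ each take nearly $T^{\gd/2}$ values. If two choices of $v$ agree in $\PP(\Z/q\Z)$, then $q$ divides a determinant. If two choices of $h$ pull back a root of $f$ to the same point, then $q$ divides a resultant. The divisor function therefore shows that, on average over $q$, both ends are uniform in $\ell^2$ up to logarithms. Any spectral gap, applied to the short middle piece $w$, then yields equidistribution.

Several ingredients are borrowed. Factoring orbit points to create bilinear forms is due to Bourgain and Kontorovich \cite{BK}, and the use of the projective line to \cite{HK}. Counting coincidences on average over the modulus is familiar from Gallagher's larger sieve \cite{Gal}; compare also Konyagin's work on missing digits \cite{Kon}. We decouple the middle piece by freezing alternate blocks, as in the appendix by Bourgain, Kontorovich and Magee to \cite{MOW}.
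\end{remark}

The upper bound for primes in \cite{K09} also acquires an explicit constant. The usual heuristic predicts the following with $1$ in place of $4/\gd$.

\begin{corollary}\label{cor:primes}
Let $f=c^2+d^2$, and let $\cX(T)$ be the number of $x\in\Or(T)$ with $(f(x),\B)=1$. Then
\[
|\Or(T,1)|\le\Big(\frac4\gd+o(1)\Big)\frac{\cX(T)}{\log T}
\prod_{p\mid\B}\frac1{1-1/p}\prod_{p\nmid\B}\frac{1-\omega(p)}{1-1/p}.
\]
\end{corollary}

In \S\ref{sec:back} we state the results we quote and describe $\Or$ by continued fractions. In \S\ref{sec:ineq} we prove a Main Inequality for a single modulus. In \S\ref{sec:prelim} we average its right side over the moduli and bound two exceptional sets. The Main Theorem is proved in \S\ref{sec:proof}. Two lemmas on the continued fraction coding are proved in the Appendices.

Vectors are rows, $|x|$ and $\|g\|$ are the Euclidean norms of a vector and a matrix, and $G=\GL_2(\Z)$. The letters $C$ and $\eta$ denote large and small positive constants which may change from line to line. Constants may depend on $\G,f,x_0,\vep,A$ and $R$.

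\section{Background Material}\label{sec:back}

\subsection{Strong Approximation and expansion}

Part (1) below is Strong Approximation \cite{MVW,W}. Part (2) is the theorem of Bourgain and Varj\'u \cite{BV} that the Cayley graphs of the reductions of $H$ to all moduli are expanders, stated in terms of representations.

\begin{theorem}\label{thm:exp}
Let $H\subset\SL_2(\Z)$ be non-elementary and generated by a finite set $S$.
\begin{enumerate}
\item There is an integer $\B_H$ such that the closure of $H$ in $\prod_p\SL_2(\Z_p)$ contains $\prod_{p\nmid\B_H}\SL_2(\Z_p)$.
\item There is $\eta_S>0$ with the following property. If a unitary representation of $H$ factors through reduction modulo some integer and has no nonzero invariant vector, then every unit vector is moved a distance at least $\eta_S$ by some element of $S$.
\end{enumerate}
\end{theorem}

\subsection{Counting in infinite volume}

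If $\G$ contains a parabolic element, then $\gd>1/2$ \cite{Be}. For a set $\cG$ of matrices, put $\cG_X=\{g\in\cG:\|g\|^2\le X\}$. We use the following weak form of \cite[Theorems 1.3 and 1.5]{BGS11}, which treat $\gd>1/2$ and $\gd\le1/2$ respectively.

\begin{theorem}\label{thm:count}
For $X\ge2$ we have $|\G_X|\asymp X^\gd$. There are $q_0\ge1$ and $\eta_0>0$ such that, for square-free $q\le X^{\eta_0}$ coprime to $q_0$, each residue class modulo $q$ contains $O(X^\gd/|\SL_2(\Z/q\Z)|)$ elements of $\G_X$.
\end{theorem}

Let $P$ be an integer polynomial in the entries of a matrix. Call a prime $p\nmid q_0$ \emph{good} for $P$ if $P$ is nonzero modulo $p$ at some matrix of determinant $1$, and also at some matrix of determinant $-1$.

\begin{lemma}\label{lem:div}
Let $\cG$ be a fixed finite union of sets $g\G g'$ with $g,g'\in G$. The following hold uniformly for $P$ of bounded degree and $X\geq2$.
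\begin{enumerate}
\item If $q\le X^{\eta_0}$ is a product of distinct good primes, then
\[
\#\{g\in\cG_X:q\mid P(g)\}\ll C^{\nu(q)}X^\gd/q.
\]
\item Fix $B\ge1$. If all primes outside a fixed finite set are good, and $|P|\le X^B$ on $\cG_X$, then
\[
\sum_{g\in\cG_X,\ P(g)\ne0}B^{\nu(P(g))}\ll X^\gd(\log X)^C.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo a good prime, $P$ has $O(p^2)$ zeros on each of the irreducible quadrics $\det=\pm1$. So (1) follows from Theorem \ref{thm:count}.

For (2) we use van der Corput's device, as in \cite{L}. Let $J=\lceil B/\eta_0\rceil$. If $P(g)\neq0$ has $j$ distinct good prime factors, let $q$ be the product of the $\lfloor j/J\rfloor$ smallest. Then $q\le X^{\eta_0}$ and $\nu(P(g))\le J\nu(q)+O(1)$. By (1), the sum is $\ll X^\gd\sum_{q\le X^{\eta_0}}\mu^2(q)(CB^J)^{\nu(q)}/q$.
\end{proof}

\subsection{Continued fractions}\label{sec:cf}

The \emph{letters} $g_a=\sm011a$, $a\ge1$, generate a free monoid in $G$, whose elements we call \emph{words}. The bottom right entry $K(w)$ of a word $w$ is its largest entry, and
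\begin{equation}\label{eq:K}
K(w)K(w')\le K(ww')\le2K(w)K(w').
\end{equation}
Words preserve the cone $\mathcal C=\{(y_1,y_2)\neq0:0\le y_1\le y_2\}$, and
\begin{equation}\label{eq:cone}
2^{-1/2}K(w)|y|\le|yw|\le2K(w)|y|\qquad(y\in\mathcal C).
\end{equation}
Put $v_0=(1,1)$ and $\hat u=v_0u/|v_0u|$. If the word $u$ has length $k$, then
\begin{equation}\label{eq:dir}
yu/|yu|=\hat u+O(2^{-k})\qquad(y\in\mathcal C).
\end{equation}
Indeed, $yu$ lies between $(0,1)u$ and $v_0u$. These two vectors have determinant $\pm1$ and norms at least $K(u)\gg2^{k/2}$.

By Euclid's algorithm, every primitive $x\in\Z^2$ with $|x|^2>2$ is uniquely of the form
\[
x=v_0w\pi,
\]
where $w$ is a nonempty word and $\pi$ is one of the eight signed permutation matrices. We call $w$ the word of $x$. Note that $K(w)\le|x|\ll K(w)$.

A \emph{state} is a coset $\sigma=w''\pi\G\in G/\G$ such that $v_0w'w''\pi\in\Or$, where $w'$ and $w''$ are words, possibly empty. The following is proved in Appendix \ref{app:A}.

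\begin{lemma}\label{lem:finite}
There are finitely many states.
\end{lemma}

A \emph{head} at the state $\sigma$ is a vector $v=v_0w'$ with $v\sigma\subset\Or$. A \emph{tail} at $\sigma$ is a matrix $h=w''\pi\in\sigma$. Every state has a head and a tail. A word $w$ \emph{joins} the state $\sigma$ to the state $\sigma'$ if $\sigma=w\sigma'$, and it is then called \emph{admissible}. In that case
\begin{equation}\label{eq:glue}
vwh\in\Or\quad\text{for every head $v$ at $\sigma$ and every tail $h$ at $\sigma'$.}
\end{equation}
Hence the cosets that occur between the letters of $w$ are states too, and all subwords of $w$ are admissible. The word of a point of $\Or$ is admissible.

By Lemma \ref{lem:finite}, all tails and all admissible words lie in a single set $\cG$ of the kind allowed in Lemma \ref{lem:div}. In particular, for all $X>0$,
\begin{equation}\label{eq:words}
\#\{w\text{ admissible}:K(w)^2\le X\}\ll X^\gd.
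\end{equation}
There is also $\gd'\in(0,\gd)$ with
\begin{equation}\label{eq:letters}
\sum_{g_a\text{ admissible}}a^{-2\gd'}<\infty.
\end{equation}
This is clear if the sum has finitely many terms. Otherwise two letters $g_a\ne g_{a'}$ join the same pair of states, so $g_a^{-1}g_{a'}=\sm1{a'-a}01$ lies in a conjugate of $\G$. Then $\gd>1/2$, and any $\gd'\in(1/2,\gd)$ will do.

The next lemma is proved in Appendix \ref{app:B}.

\begin{lemma}\label{lem:rich}
There is an integer $b\ge1$ with the following property. Let $E(\sigma,\sigma')$ be the set of words of length $b$ that join $\sigma$ to $\sigma'$. If this set is nonempty, then it contains words $e^{(0)},e^{(1)},e^{(2)}$ such that $\gamma_i=e^{(0)}(e^{(i)})^{-1}$, $i=1,2$, generate a free subgroup of $\SL_2(\Z)$ of rank two.
\end{lemma}

\subsection{Weighted sieve}

We use Greaves' linear sieve \cite{G82,G86}, \cite[Chapter 5]{G01} in the following form. The numbers $\kappa_R$ are his constants, rounded up.

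\begin{theorem}\label{thm:sieve}
Fix $R\ge3$ and $0<g<R-\kappa_R$. Fix a multiplicative function $\omega'\ge0$ with $\sup_p\omega'(p)<1$ and $\sum_{p<z}\omega'(p)\log p=\log z+O(1)$. Let $D$ be large, and let $\mathcal A$ be a finite sequence of positive integers $a\le D^g$, none of which is divisible by the square of a prime $p\le D$. Suppose that
\[
\sum_{q\le D}\mu^2(q)3^{\nu(q)}\big|\#\{a\in\mathcal A:q\mid a\}-\omega'(q)\cX\big|\ll\cX(\log D)^{-3}.
\]
Then $\gg\cX/\log D$ terms of $\mathcal A$ have at most $R$ prime factors, counted with multiplicity.
\end{theorem}

\section{The Main Inequality}\label{sec:ineq}

We first choose $\B$. For a matrix $g$, let $\cR(g)$ be the resultant of $f$ and the binary quadratic form $x\mapsto\det(x,xg)$. It is an integer polynomial in the entries of $g$. For $g\in G$, it vanishes exactly when $g$ fixes a root of $f$ in $\PP(\mathbb C)$. These roots are irrational, so $\cR$ is nonzero at $g_+=\sm1101$ and at $g_-=\sm100{-1}$.

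To each nonempty $E=E(\sigma,\sigma')$ attach the group $H_E$ generated by the commutators $[\gamma_1,\gamma_2]$ and $[\gamma_1^2,\gamma_2]$, with $\gamma_i$ as in Lemma \ref{lem:rich}. It is free of rank two, hence non-elementary. Put
\[
\B:=n!\,q_0\,\big|\operatorname{disc}(f)\,\cR(g_+)\cR(g_-)\big|\prod_E\B_{H_E}.
\]
For $p\nmid\B$ we then have $\rho(p^2)=\rho(p)\le n<p$.

Fix $q$ coprime to $\B$, and let $Y=(\Z/\B\Z)^2\times\PP(\Z/q\Z)$. The group $G$ acts unitarily on $\ell^2(Y)$ from the right, by $\one_yg=\one_{yg}$. Let $\Pi$ be the orthogonal projection that subtracts the mean over the second coordinate. It commutes with $G$. Denote its image by $\mathcal H$.

Call $\phi:E\to\mathbb C$ \emph{balanced} if there are $t\in[\gd,2]$ and $M>0$ with
\[
M\le|\phi(e)|K(e)^{2t}\le2^{10}M\qquad(e\in E).
\]
There is no condition on the argument of $\phi$. By \eqref{eq:K} and \eqref{eq:letters}, the sum $\sum_{e\in E}K(e)^{-2\gd}$ converges. There are only finitely many sets $E$, so every balanced $\phi$ satisfies
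\begin{equation}\label{eq:bal}
|\phi(e^{(i)})|\gg\|\phi\|_1\qquad(i=0,1,2).
\end{equation}

\begin{lemma}\label{lem:contract}
There is $\lambda<1$, independent of $q$, such that for every $E$, every balanced $\phi$ and every $F\in\mathcal H$,
\[
\Big\|\sum_{e\in E}\phi(e)\,Fe\Big\|\le\lambda\|\phi\|_1\|F\|.
\]
\end{lemma}

\begin{proof}
Normalize so that $\|\phi\|_1=\|F\|=1$, and consider the unit vectors $F_e=(\phi(e)/|\phi(e)|)Fe$. Define $\zeta\ge0$ by
\[
\zeta^2:=1-\Big\|\sum_e|\phi(e)|F_e\Big\|^2=\frac12\sum_{e,e'}|\phi(e)\phi(e')|\,\|F_e-F_{e'}\|^2.
\]
By \eqref{eq:bal}, the vectors $F_{e^{(i)}}$ lie within $O(\zeta)$ of one another. Hence $\|F\gamma_i-z_iF\|\ll\zeta$ for some complex numbers $z_1,z_2$ of modulus one. These scalars cancel in a commutator. So both generators of $H_E$ move $F$ by $O(\zeta)$.

By Theorem \ref{thm:exp}(1), the image of $H_E$ modulo $\B q$ contains $\{I\}\times\SL_2(\Z/q\Z)$. This group is transitive on $\PP(\Z/q\Z)$, so $\mathcal H$ has no nonzero $H_E$-invariant vector. Theorem \ref{thm:exp}(2) now gives $\zeta\gg1$.
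\end{proof}

For a primitive vector $x$, let $[x]$ be its class in $\PP(\Z/q\Z)$. For $\xi\in\PP(\Z/q\Z)$ put
\[
\psi_{q,\xi}(x):=\one_{x\equiv x_0\,(\B)}\Big(\one_{[x]=\xi}-\frac1{|\PP(\Z/q\Z)|}\Big).
\]
Then
\begin{equation}\label{eq:r}
r(q)=\sum_{f(\xi)\equiv0\,(q)}\ \sum_{x\in\Or(T)}\psi_{q,\xi}(x).
\end{equation}
For finitely supported functions $\alpha$ on primitive vectors and $\beta$ on $G$, define
\[
\cE_q(\alpha):=\sum_{q\mid\det(v,v')}|\alpha(v)\alpha(v')|,\qquad
\cE'_{q,\xi}(\beta):=\sum_{\xi h^{-1}=\xi h'^{-1}}|\beta(h)\beta(h')|.
\]

\begin{theorem}[Main Inequality]\label{thm:ineq}
Let $u_0,\dots,u_k\in G$. For $1\le j\le k$, let $\phi_j$ be a balanced function on a set $E_j$ of the form $E(\sigma,\sigma')$. Then
\begin{multline*}
\Big|\sum_{v,h}\ \sum_{e_j\in E_j}\alpha(v)\phi_1(e_1)\cdots\phi_k(e_k)\beta(h)\,
\psi_{q,\xi}(vu_0e_1u_1\cdots e_ku_kh)\Big|\\
\le\lambda^k\,\cE_q(\alpha)^{1/2}\,\cE'_{q,\xi}(\beta)^{1/2}\prod_{j=1}^k\|\phi_j\|_1.
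\end{multline*}
\end{theorem}

\begin{proof}
Let $\bar x$ be the image of $x$ in $Y$, and let $y_0=(x_0,\xi)\in Y$. We have $\psi_{q,\xi}(xh)=(\Pi\one_{\bar x})(y_0h^{-1})$. Put
\[
F=\sum_v\alpha(v)\one_{\bar v},\qquad F'=\sum_h\beta(h)\one_{y_0h^{-1}},\qquad M_j=\sum_{e\in E_j}\phi_j(e)\,e,
\]
where $M_j$ is regarded as an operator on $\mathcal H$. The sum to be estimated is
\[
\sum_{y\in Y}\big((\Pi F)u_0M_1u_1\cdots M_ku_k\big)(y)\,F'(y).
\]
Now $\|\Pi F\|^2\le\|F\|^2\le\cE_q(\alpha)$ and $\|F'\|^2\le\cE'_{q,\xi}(\beta)$. Apply Cauchy--Schwarz, and then Lemma \ref{lem:contract} $k$ times.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

Keep the notation of part (1) of the Main Theorem. We may assume that $\vep<1/4$ and that $A$ is an integer. Put
\[
V:=T^{(1-\vep)/2}.
\]
Let $\cM$ be the multiset of pairs $(q,\xi)$, where $q\in\cQ$ and $\xi$ is a root of $f$ in $\PP(\Z/q\Z)$, with each pair repeated $A^{\nu(q)}$ times. Since $(An)^{\nu(q)}\ll T^{\vep/2}$, and since the moduli are cube-free,
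\begin{equation}\label{eq:M}
|\cM|\ll V^\gd,\qquad
\#\{(q,\xi)\in\cM:q\mid N\}\le(1+2An)^{\nu(N)}\quad(N\ne0).
\end{equation}

\subsection{Sums over heads and tails}

For heads $v=v_0w$ and tails $h=w\pi$, at any state, with $V\le K(w)^2\le T$, put
\[
\alpha^*(v)=K(w)^{-2\gd},\qquad\beta^*(h)=K(w)^{-2\gd}.
\]
Let $\alpha^*$ and $\beta^*$ vanish elsewhere. Both functions are bounded by $V^{-\gd}$. By \eqref{eq:words}, both have total mass $O(\log T)$.

\begin{lemma}\label{lem:energy}
We have
\[
\sum_{(q,\xi)\in\cM}\cE_q(\alpha^*)\ll(\log T)^C,\qquad
\sum_{(q,\xi)\in\cM}\cE'_{q,\xi}(\beta^*)\ll(\log T)^C.
\]
\end{lemma}

\begin{proof}
Heads are primitive and have positive entries, so $\det(v,v')=0$ only if $v=v'$. These terms contribute $\ll|\cM|V^{-\gd}\log T\ll\log T$ to the first sum. By \eqref{eq:M}, the other terms contribute at most
\[
\sum_{v'}\alpha^*(v')\sum_{v\ne v'}\alpha^*(v)(1+2An)^{\nu(\det(v,v'))}.
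\]
Fix $v'$. Every $p\nmid\B$ is good for $P(g)=\det(v_0g,v')$. Split the inner sum into dyadic ranges $K(w)^2\asymp X$, where $T^{1/4}\le X\le T$. Lemma \ref{lem:div}(2) bounds each range by $O((\log T)^C)$. This proves the first estimate.

Now suppose that $\xi h^{-1}=\xi h'^{-1}$. Then $g=h^{-1}h'$ fixes $\xi$, so $\xi$ is a common root modulo $q$ of $f(x)$ and $\det(x,xg)$. The ideal that these two forms generate in $\Z[c,d]$ contains $\cR(g)c^{n+1}$ and $\cR(g)d^{n+1}$. Therefore
\[
q\mid\cR(h^{-1}h').
\]

The stabilizer in $G$ of an irrational point of $\PP(\mathbb C)$ is either finite or has a subgroup of finite index generated by a hyperbolic element. So for each $h$ in the support of $\beta^*$, only $O(\log T)$ elements $h'$ of that support satisfy $\cR(h^{-1}h')=0$. These terms contribute $\ll|\cM|V^{-\gd}(\log T)^2\ll(\log T)^2$.

For the remaining terms, fix $h$ and argue as in the first paragraph with $P(g)=\cR(h^{-1}g)$. Its values are $O(T^n)$. Every $p\nmid\B$ is good for it, as one sees by taking $g=hg_\pm$.
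\end{proof}

\subsection{Exceptional points}

Every $p\nmid\B$ is good for $P(g)=f(v_0g)$, and $f$ does not vanish on $\Or$. By Cauchy--Schwarz and Lemma \ref{lem:div}(2), for fixed $B\geq1$ and any $\cZ\subset\Or(2T)$ we have
\begin{equation}\label{eq:Z}
\sum_{x\in\cZ}B^{\nu(f(x))}\ll|\cZ|^{1/2}T^{\gd/2}(\log T)^C.
\end{equation}
This lets us discard a small set of points for all moduli at once.

With a small constant $\tau>0$, to be fixed in the next lemma, put
\[
k:=\lfloor\tau\sqrt{\log T}\rfloor,\qquad L:=(k+1)k+kb,\qquad\Delta:=2^{-k/2}.
\]
Call $x\in\Or$ \emph{regular} if its word factors as $w_-w_0w_+$, where
\begin{enumerate}
\item $w_-$ is the shortest initial segment with $K(w_-)^2\ge V$,
\item $w_0$ has length $L$, and
\item $V\le K(w_\pm)^2\le T$.
\end{enumerate}

\begin{lemma}\label{lem:irreg}
If $\tau$ is small enough, then all but $O(T^{\gd-\eta})$ points of $\Or(T)$ are regular.
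\end{lemma}

\begin{proof}
Let $x\in\Or(T)$ be irregular, with $|x|^2>2$. Its word factors as $w_1w_2w_3$, where $K(w_1)^2<V$, $K(w_3)^2<V$, and $w_2$ has length at most $L+1$. By \eqref{eq:K}, we have $\prod_iK(w_i)^2\le T$. By \eqref{eq:words} and \eqref{eq:letters}, the number of such $x$ is
\[
\ll\sum_{w_1,w_2,w_3}\Big(\frac T{\prod_iK(w_i)^2}\Big)^{\gd'}
\ll T^{\gd'}V^{2(\gd-\gd')}C^L=T^{\gd-\vep(\gd-\gd')}C^L.
\]
Here $C$ does not depend on $\tau$, and $L\sim\tau^2\log T$.
\end{proof}

\begin{lemma}\label{lem:shell}
The number of $x\in\Or$ with $\big||x|^2-T\big|\le2\Delta T$ is $O(T^\gd\Delta^\eta)$.
\end{lemma}

\begin{proof}
Put $U=\Delta^{-1/4}=T^{o(1)}$. Let $w'$ be the shortest initial segment of the word of $x$ with $K(w')^2\ge U$, and write $x=vh$ with $v=v_0w'$.

If $K(w')^2>U^2$, then $w'=w_1g_a$ with $K(w_1)^2<U$ and $a^2>U/4$. By \eqref{eq:words} and \eqref{eq:letters}, the number of such $x$ is
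\[
\ll\sum_{w_1,a}\Big(\frac T{a^2K(w_1)^2}\Big)^\gd\ll T^\gd U^{\gd'-\gd}\log U.
\]

Otherwise $X\le K(w')^2<2X$ for one of $O(\log U)$ values $X\in[U,U^2]$. Then $\|h\|^2\asymp T/X$, and there are $O((T/X)^\gd)$ choices for $h$. Fix one, and let $\Lambda\asymp\sqrt{T/X}$ be its larger singular value. There is a unit vector $y$, depending only on $h$, such that $|vh|=\Lambda|v\cdot y|+O(|v|/\Lambda)$. Since $X/T\le\Delta$, we obtain
\[
|v\cdot y|=\sqrt T/\Lambda+O(\Delta\sqrt X),\qquad|v|\ll\sqrt X.
\]
Thus $v$ lies in one of two rectangles of area $O(\Delta X)=O(\Delta^{1/2})$. For large $T$ this area is less than $1/2$, so the integer points of each rectangle are collinear.

Write such a line as $m\cdot v=m_0$, with $m\in\Z^2$ primitive and $m_0\in\Z$. Every $p\nmid\B$ is good for $P(g)=m\cdot(v_0g)-m_0$. Lemma \ref{lem:div}(1), applied with one prime $p\asymp X^{\eta_0}$, leaves $O(X^{\gd-\eta_0})$ choices for $w'$. So this case gives $O(T^\gd U^{-\eta_0}\log U)$ points in all.
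\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Part (1)}

We have $|\Or(T)|\ll T^\gd$ by \eqref{eq:words}. For the lower bound, let $\G'$ be the kernel of reduction modulo $\B$ in $\G$. It has finite index, so $|\G'_X|\gg X^\gd$. Choose $x_1\in x_0\G'$ not parallel to $x_0$. Each $\gamma\in\G'$ satisfies $\|\gamma\|\ll|x_i\gamma|$ for $i=0$ or $i=1$. For given $i$ and $x$, the solutions $\gamma\in\SL_2(\Z)$ of $x_i\gamma=x$ form an arithmetic progression whose difference has norm $\asymp|x|$. Only $O(1)$ of them have $\|\gamma\|\ll|x|$. Hence $|\Or^*(T)|\gg T^\gd$.

We turn to \eqref{eq:BV}. Write a regular point as
\begin{equation}\label{eq:x}
x=v\,u_0e_1u_1\cdots e_ku_k\,h,\qquad v=v_0w_-,\quad h=w_+\pi,
\end{equation}
where each $u_j$ has length $k$ and each $e_j$ has length $b$. Let $\sigma_j$ and $\sigma_j'$ be the states at the left and right ends of $u_j$. The \emph{frame} of $x$ is the list $(u_j,\sigma_j,\sigma_j')_{0\le j\le k}$.

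By \eqref{eq:glue}, the regular points with a given frame form a product set. Each arises exactly once from \eqref{eq:x} through the following independent choices:
\begin{itemize}
\item a head $v$ at $\sigma_0$ that satisfies the conditions on $w_-$,
\item a word $e_j\in E_j:=E(\sigma_{j-1}',\sigma_j)$ for each $j$, and
\item a tail $h$ at $\sigma_k'$ that satisfies the condition on $w_+$.
\end{itemize}
The norm nearly factors over this product. Define
\[
N(x):=|vu_0|^2\,\prod_{j=1}^k|\hat u_{j-1}e_ju_j|^2\ |\hat u_kh|^2.
\]
By \eqref{eq:cone} and \eqref{eq:dir}, we have $|yu_jw|=|yu_j|\,|\hat u_jw|\,(1+O(2^{-k}))$ for every $y\in\mathcal C$ and every word $w$. Applying this $k+1$ times gives
\begin{equation}\label{eq:N}
|x|^2=N(x)\big(1+O(k2^{-k})\big)=N(x)\big(1+o(\Delta)\big).
\end{equation}

Let $W$ be the continuous function that equals $1$ on $[0,1]$, vanishes on $[1+\Delta,\infty)$, and is linear in between. Put
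\[
S(q,\xi):=\sum_{x\text{ regular}}W(N(x)/T)\,\psi_{q,\xi}(x).
\]
By \eqref{eq:N}, the weight in this sum agrees with the indicator function of $\Or(T)$ outside the exceptional sets of Lemmas \ref{lem:irreg} and \ref{lem:shell}. Their union $\cZ$ lies in $\Or(2T)$ and has $O(T^\gd\Delta^\eta)$ elements. By \eqref{eq:M},
\[
\sum_{(q,\xi)\in\cM}|\psi_{q,\xi}(x)|\le(1+2An)^{\nu(f(x))}+\sum_{q\le T}\frac{(An)^{\nu(q)}}q,
\]
and the last sum is $O((\log T)^C)$. So \eqref{eq:r} and \eqref{eq:Z} give
\begin{equation}\label{eq:reduce}
\sum_{q\in\cQ}A^{\nu(q)}|r(q)|\le\sum_{(q,\xi)\in\cM}|S(q,\xi)|+O\big(T^\gd\Delta^\eta(\log T)^C\big).
\end{equation}

Let $t=\gd+1/\log T$. Mellin inversion reads
\[
W(y)=\frac1{2\pi i}\int_{\Re s=t}\widetilde W(s)y^{-s}\,ds,\qquad
\widetilde W(s)=\frac{(1+\Delta)^{s+1}-1}{\Delta s(s+1)}.
\]
On this line $|\widetilde W(s)|\ll\min(|s|^{-1},\Delta^{-1}|s|^{-2})$, so $\int|\widetilde W(s)|\,|ds|\ll\log T$. For a fixed frame and fixed $s$, the weight $N(x)^{-s}$ is the product of
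\[
\alpha(v)=|vu_0|^{-2s},\qquad\phi_j(e_j)=|\hat u_{j-1}e_ju_j|^{-2s},\qquad\beta(h)=|\hat u_kh|^{-2s}.
\]
Here $\alpha$ and $\beta$ are restricted to the heads and tails listed above. By \eqref{eq:K} and \eqref{eq:cone}, the ratio $|\hat u_{j-1}eu_j|/(K(e)K(u_j))$ lies in $[2^{-1/2},4]$, so each $\phi_j$ is balanced. Also $|\alpha|\ll K(u_0)^{-2t}\alpha^*$ and $|\beta|\ll\beta^*$. The Main Inequality therefore gives
\begin{equation}\label{eq:S}
S(q,\xi)\ll T^\gd(\log T)\,\lambda^k\,\mathcal F\,\cE_q(\alpha^*)^{1/2}\cE'_{q,\xi}(\beta^*)^{1/2},
\end{equation}
where
\[
\mathcal F:=\sum_{\text{frames}}\ \sum_{e_j\in E_j}K(u_0)^{-2t}\prod_{j=1}^k|\hat u_{j-1}e_ju_j|^{-2t}.
\]

As in \eqref{eq:N}, the summand of $\mathcal F$ is $\asymp K(w_0)^{-2t}$, where $w_0=u_0e_1\cdots e_ku_k$. The admissible word $w_0$ and the state $\sigma_k'$ determine both the frame and the $e_j$. Hence, by \eqref{eq:words},
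\[
\mathcal F\ll\sum_{w\text{ admissible}}K(w)^{-2t}\ll\log T.
\]
This bound also justifies interchanging the sum and the integral above.

Sum \eqref{eq:S} over $\cM$, using Cauchy--Schwarz and Lemma \ref{lem:energy}. Then \eqref{eq:reduce} becomes
\[
\sum_{q\in\cQ}A^{\nu(q)}|r(q)|\ll T^\gd(\log T)^C\big(\lambda^k+\Delta^\eta\big).
\]
Since $k\asymp\sqrt{\log T}$ and $\Delta=2^{-k/2}$, this proves \eqref{eq:BV}.

\subsection{Part (2)}

By primitivity, we can choose $x_0$ with $(f(x_0),\B)=1$. Then no value of $f$ on $\Or^*(T)$ has a prime factor dividing $\B$. Put $D=T^{\gd/2-3\vep}$. We have $|f(x)|\ll T^{n/2}$ and $n/\gd<R-\kappa_R$. So if $\vep$ is small enough, then $|f(x)|\le D^g$ for some fixed $g<R-\kappa_R$.

Before sieving we remove square factors. Let $P_D$ be the product of the primes $p\le D$ with $p\nmid\B$, and put
\[
\chi(x):=\sum_{m\mid P_D,\ m^2\mid f(x)}\mu(m)\in\{0,1\}.
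\]
Let $\mathcal A$ be the sequence of values $|f(x)|$ with $x\in\Or^*(T)$ and $\chi(x)=1$. None of them is divisible by the square of a prime $p\le D$.

Let $\chi_0(x)$ be the part of the sum $\chi(x)$ with $m\le T^\vep$. If $\chi(x)\ne\chi_0(x)$, then $m^2\mid f(x)$ for some $m\mid P_D$ with $m>T^\vep$. By removing primes from $m$ one at a time, we may assume that $T^\vep<m\le T^\vep D$. Apply \eqref{eq:BV} to the set of these squares $m^2$. Since $\omega(m^2)\le n^{\nu(m)}m^{-2}$, the number of such $x\in\Or^*(T)$ is $O(T^\gd e^{-\eta\sqrt{\log T}})$. Moreover $|\chi(x)-\chi_0(x)|\le2^{\nu(f(x))}$, so \eqref{eq:Z} gives
\[
\sum_{q\le D}\mu^2(q)3^{\nu(q)}\sum_{\substack{x\in\Or^*(T)\\q\mid f(x)}}|\chi(x)-\chi_0(x)|\ll T^\gd e^{-\eta\sqrt{\log T}}.
\]

For square-free $q\le D$ coprime to $\B$, we have
\[
\sum_{\substack{x\in\Or^*(T)\\q\mid f(x)}}\chi_0(x)
=\sum_{\substack{m\mid P_D\\m\le T^\vep}}\mu(m)\Big(\omega([q,m^2])\,|\Or^*(T)|+r([q,m^2])\Big).
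\]
The least common multiple $[q,m^2]$ is cube-free and at most $T^{\gd/2-\vep}$. It determines $m$, and it determines $q$ up to $2^{\nu(m)}$ choices. So the remainders, summed over $q$ with weight $3^{\nu(q)}$, are bounded by \eqref{eq:BV} with $A=6$. Dropping the condition $m\le T^\vep$ from the main terms costs, after the same summation,
\[
\ll T^\gd(\log T)^C\sum_{m>T^\vep}C^{\nu(m)}m^{-2}\ll T^{\gd-\vep/2}.
\]
The completed main term is $\omega'(q)\cX$, where
\[
\cX=|\Or^*(T)|\prod_{p\mid P_D}\big(1-\omega(p^2)\big)\asymp T^\gd,\qquad
\omega'(p)=\frac{\omega(p)-\omega(p^2)}{1-\omega(p^2)}\quad(p\nmid\B).
\]
Set $\omega'(p)=0$ for $p\mid\B$. Then the moduli that are not coprime to $\B$ have no remainder.

For $p\nmid\B$ we have $\omega'(p)\le n/(n+2)$ and $\omega'(p)=\rho(p)/p+O(p^{-2})$. Since $f$ is irreducible, the prime ideal theorem gives $\sum_{p<z}\omega'(p)\log p=\log z+O(1)$. Thus all hypotheses of Theorem \ref{thm:sieve} hold, and
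\[
|\Or(T,R)|\gg\cX/\log D\gg T^\gd/\log T.
\]
This completes the proof of the Main Theorem.

\subsection{The corollaries}

Corollary \ref{cor:R} is the case $n=2$ of part (2), because
\[
2/2.925<0.684,\qquad2/3.896<0.514,\qquad2/4.875<0.411.
\]

For Corollary \ref{cor:primes}, add up \eqref{eq:BV} over the classes $x_0$ modulo $\B$ with $(f(x_0),\B)=1$. Let $\mathfrak S$ be the Euler product in the statement, and let $D=T^{\gd/2-\vep}$. Selberg's upper bound sieve of level $D$ (see \cite[Chapter 2]{G01}) shows that at most $(2+o(1))\mathfrak S\,\cX(T)/\log D$ of the values have no prime factor below $\sqrt D$. The points with $f(x)\le D$ number only $O(T^{\gd/2})$. Now let $\vep\to0$.

\appendix

\section{Proof of Lemma \ref{lem:finite}}\label{app:A}

Let $\mathcal T$ be the tree whose vertices are the edges and the triangles of the Farey tessellation, joined by incidence. The group $G$ acts on $\mathcal T$ from the right. For $h\in G$, let $\langle h\rangle$ be the Farey edge whose endpoints in $\PP(\mathbb R)$ are the two rows of $h$. Then $\langle hg\rangle=\langle h\rangle g$, and each edge comes from eight matrices. The positive combinations of the rows of $h$ fill one of the two open arcs cut off by $\langle h\rangle$. Call this arc $J(h)$.

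Choose a finite subtree $\mathcal T_0$ that contains $\langle I\rangle$ and $\langle\gamma\rangle$ for all $\gamma$ in a finite symmetric generating set of $\G$. Then $\mathcal T_0\G$ is connected. So it contains the path from $\langle I\rangle$ to $\langle\gamma\rangle$ for every $\gamma\in\G$.

Let $h\G$ be a state, with $h=w''\pi$ and $x=v_0w'h=(0,1)\gamma$ for some $\gamma\in\G$. The vector $v_0w'$ is positive and the matrix $w''$ is nonnegative, so
\[
x\in J(h)\subset J(\pi).
\]
Hence the endpoints of $\langle I\rangle=\langle\pi\rangle$ lie outside $J(h)$, while the endpoint $x$ of $\langle\gamma\rangle$ lies inside it. Farey edges do not cross, so $\langle h\rangle$ either equals $\langle I\rangle$ or separates $\langle I\rangle$ from $\langle\gamma\rangle$. In both cases $\langle h\rangle\in\mathcal T_0\G$. This leaves finitely many possibilities for $h\G$. \qed

\section{Proof of Lemma \ref{lem:rich}}\label{app:B}

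We recall that every matrix $\sm{p'}p{q'}q\in G$ with $0<p<q$ and $0<q'<q$ is a word. To see this, expand $p/q=[0;a_1,\dots,a_j]$, choosing the parity of $j$ so that $g_{a_1}\cdots g_{a_j}$ has the same determinant as the given matrix. The two matrices have the same second column, so their first columns differ by an integer multiple of it. Both lower left entries lie in $(0,q)$, so the multiple is zero.

A \emph{loop} at $\sigma$ is a nonempty word that joins $\sigma$ to itself. Equivalently, it is a nonempty word in the stabilizer $\G_\sigma$ of $\sigma$, which is a conjugate of $\G$. We first show that a state with one loop has many.

Let $w$ be a loop at $\sigma$. It has even length, so it has positive entries and is hyperbolic. If $\Lambda>1$ is its larger eigenvalue, then $\Lambda^{-N}w^N\to r^{\mathsf T}l$, where $l$ and $r^{\mathsf T}$ are left and right eigenvectors. They satisfy $0<l_1<l_2$ and $0<r_1<r_2$; the inequalities are strict because the slopes are irrational. Since $\G_\sigma$ is non-elementary, there is $\gamma\in\G_\sigma$ such that $l\gamma$ is not an eigenvector of $w$. Then $l\gamma r^{\mathsf T}\ne0$, and
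\[
\Lambda^{-2N}w^N\gamma w^N\longrightarrow(l\gamma r^{\mathsf T})\,r^{\mathsf T}l.
\]
So for large $N$, one of $\pm w^N\gamma w^N$ is a word. Its square $w'$ is a loop at $\sigma$ that does not preserve the line of $l$.

Two hyperbolic elements of a discrete group share both fixed points or none. Hence $w$ and $w'$ share none, and all sufficiently high powers of them generate a free group of rank two. Let $m$ be the number of states. We can choose such powers $y_1,y_2$ of a common length $b_0/2$, where $b_0$ is a multiple of $m!$ that does not depend on $\sigma$. The loops
\[
z_0=y_1y_1,\qquad z_1=y_1y_2,\qquad z_2=y_2y_1
\]
all have length $b_0$. With $y=y_1y_2^{-1}$, we have $z_0z_2^{-1}=y$ and $z_0z_1^{-1}=y_1yy_1^{-1}$. These two elements generate a free group of rank two, because $\{y_1,y\}$ is a free basis of $\langle y_1,y_2\rangle$.

Now put $b=b_0m^2$, and let $e\in E(\sigma,\sigma')$. Cut $e$ into $b_0m$ segments of length $m$. Each segment repeats a state, so it contains a loop of length at most $m$. At least $b_0$ of these loops have the same length $j$. Delete $b_0/j$ of them, and in place of one deleted loop insert the loop $z_i$ belonging to its state. This gives words $e^{(i)}=w_1z_iw_2\in E(\sigma,\sigma')$ for $i=0,1,2$, where $w_1$ and $w_2$ do not depend on $i$. Since
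\[
e^{(0)}(e^{(i)})^{-1}=w_1z_0z_i^{-1}w_1^{-1},
\]
the lemma follows. \qed

\end{document}
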